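\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Turing determinacy implies the axiom of determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\DCR}{\ensuremath{\mathrm{DC}_{\mathbb{R}}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pass}{{\ast}}
\newcommand{\res}{{\upharpoonright}}
\begin{document}
\maketitle

\begin{abstract}
Turing determinacy (TD) is the statement that every set of Turing degrees contains a cone or is disjoint from a cone. Martin proved that it follows from the axiom of determinacy (AD). We prove the converse in ZF with dependent choice for reals. We first show that under TD every set of reals has the Baire property. Second, we apply this in a space of reals generic for pointed perfect trees, and conclude that under TD every set cofinal in the Turing degrees contains all paths through some pointed perfect tree. Finally, we use an undetermined game to construct a cofinal set with no such tree.
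\end{abstract}

\section{Introduction}
A set of reals (elements of $2^\omega$) is Turing invariant if it is closed under $\equiv_T$, and the cone above a real $z$ is the set of reals that compute $z$. Martin \cite{Martin} showed that AD has the following consequence.

\medskip\noindent\textbf{Definition:} Turing determinacy, or TD, states that every Turing invariant set of reals contains a cone or is disjoint from a cone.

\medskip
TD supplies the cone measure on which much of the theory of AD depends, but it concerns only a very special kind of set. Whether it implies AD in return has been open for more than fifty years, and the prevailing conjecture is that it does (see Woodin \cite{Woodin}). Between the two axioms lies a third, which we name as in Peng, Wu and Yu \cite{PWY}.

\medskip\noindent\textbf{Definition:} A set of reals is cofinal if it meets every cone. A perfect tree $T\subseteq 2^{<\omega}$ is pointed if every member of its set of paths $[T]$ computes $T$. Strong Turing determinacy, or sTD, states that every cofinal set contains $[T]$ for some pointed $T$.

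\medskip
We prove the conjecture over ZF + \DCR: \emph{in this theory TD, sTD and AD are equivalent} (Theorem \ref{main}). Here \DCR\ is dependent choice for relations on the reals. We work in ZF + \DCR\ throughout, and use countable choice for sets of reals without comment.

The central step is the passage from TD to sTD. We force with the pointed trees in a countable Turing ideal. For this forcing, every real Turing equivalent to a sufficiently generic real is itself generic. So a property of the generic paths through a tree $T$ holds of \emph{all} paths through $T$ in a generic degree. This is a statement about degrees, and TD spreads it to a cone. The argument needs the Baire property, which we derive from TD in Section 2, and it is carried out in Section 3. In Section 4 we go on from sTD to AD. No inner model theory, scales or determinacy theorems are used in these three steps.

The closest earlier results are due to Woodin, and have the same base theory. He showed that TD implies AD in $L(\mathbb{R})$ (see Cody \cite{Cody} for a proof by core model induction), and later that TD implies that every Suslin set is determined \cite{Woodin}. For analytic sets, Turing determinacy implies determinacy by way of sharps, by theorems of Harrington \cite{Harrington} and Martin \cite{Martin70}. Less was known about arbitrary sets. Sami \cite{Sami} derived the continuum hypothesis from TD, and Peng and Yu \cite{PY} derived countable choice for reals. Woodin showed that sTD gives the classical regularity properties (see \cite{PWY}). Whether TD does so is raised as an open question in \cite{HHS} and \cite{PWY}.

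\section{The Baire Property}
Our first goal is to show that under TD every set has the Baire property. To bring TD to bear on a set which is not invariant, we attach to each Turing degree a countable set of mutually generic reals, and show that this set can be prescribed almost at will. The construction is performed on all degrees at once, in a Borel way. This is the method by which Marks placed any countable structure with trivial definable closure on the classes of any aperiodic countable Borel equivalence relation (see Chen and Kechris \cite[Theorem 1.11]{CK}).

We let $\Phi_e$ be the $e$th $\{0,1\}$-valued Turing functional, and $s_0,s_1,\ldots$ a recursive list of $2^{<\omega}$. We write $N_s$ for the set of reals extending the string $s$, and denote concatenation by juxtaposition.

\medskip\noindent\textbf{Definition:} A set $B\subseteq 2^\omega$ is $w$-independent if it is countable and dense and, for each $n\geq 1$, every $n$-tuple of distinct members of $B$ lies in every dense $\Sigma^0_1(w)$ subset of $(2^\omega)^n$.

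\begin{lemma}\label{label}
There is a Borel function $r:2^\omega\to 2^\omega$ such that for every real $x$ the set $R(x)=\{r(y)\mid y\equiv_T x\}$ is $x$-independent.
\end{lemma}
\begin{proof}
Let $U^y_{n,m}$ be the $m$th $\Sigma^0_1(y)$ subset of $(2^\omega)^n$. List all tuples $(n,m,\langle d_i,e_i,t_i\rangle_{i<n})$ in which $n\geq 1$, the $d_i$ and $e_i$ are indices, and the $t_i$ are pairwise incompatible strings. Given the $k$th such tuple, call $(y_0,\ldots,y_{n-1})$ a $k$-block if for all $i<n$,
$$t_i\subseteq y_i,\qquad \Phi_{d_i}^{y_0}=y_i,\qquad \Phi_{e_i}^{y_i}=y_0.$$
A member of a $k$-block determines its place $i$ in the block, since the $t_i$ are incompatible. It then determines $y_0$, and so the whole block. Hence each real belongs to at most one $k$-block, and this block is a Borel function of the real.

We define strings $r_0(y)\subsetneq r_1(y)\subsetneq\cdots$ for all $y$ simultaneously. Let $r_0(y)=s_n$ if $y$ extends $0^n1$, and let $r_0(0^\omega)$ be empty. At stage $k$, consider each $k$-block $(y_0,\ldots,y_{n-1})$. If there are strings $u_i\supsetneq r_k(y_i)$ with
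$$N_{u_0}\times\cdots\times N_{u_{n-1}}\subseteq U^{y_0}_{n,m},$$
take the least such tuple of strings and set $r_{k+1}(y_i)=u_i$. For every real $y$ not treated in this way, let $r_{k+1}(y)=r_k(y)0$. Each $r_k$ is Borel, and so is $r(y)=\bigcup_k r_k(y)$.

The set $R(x)$ is countable, and it is dense because $r(0^n1x)$ extends $s_n$. Suppose $y_0,\ldots,y_{n-1}\equiv_T x$ are distinct and $U\subseteq(2^\omega)^n$ is a dense $\Sigma^0_1(x)$ set. There is a $k$ for which these reals form a $k$-block and $U=U^{y_0}_{n,m}$. As $U$ is dense and open, the strings sought at stage $k$ exist. So $(r(y_0),\ldots,r(y_{n-1}))\in U$.
\end{proof}

Independence concerns only finite tuples. Together with density, however, it gives a generic enumeration.

\begin{lemma}\label{enum}
Let $B$ be $w$-independent. Let $N\subseteq(2^\omega)^\omega$ be nonempty and open, and let $U_0,U_1,\ldots$ be dense $\Sigma^0_1(w)$ subsets of $(2^\omega)^\omega$. Then some sequence in $N\cap\bigcap_k U_k$ has range $B$.
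\end{lemma}
\begin{proof}
Since $B$ is dense, it has infinitely many members in each $N_s$. So we can begin with a nonempty tuple of distinct members of $B$ all of whose infinite extensions lie in $N$.

At step $k$ we have distinct $b_0,\ldots,b_{n-1}\in B$. The projection of $U_k$ to the first $n$ coordinates is a dense $\Sigma^0_1(w)$ set, so it contains this tuple. Thus some point of $U_k$ begins with $b_0,\ldots,b_{n-1}$. A basic neighborhood of that point inside $U_k$ restricts only finitely many further coordinates, and we fill these with new, distinct members of $B$. Every infinite extension of the resulting tuple lies in $U_k$. We finish the step by appending the $k$th member of $B$, in some fixed enumeration, if it has not yet appeared.
\end{proof}

\begin{lemma}\label{onto}
For every real $z$ there is a real $w$ such that every $w$-independent set is $R(x)$ for some $x\geq_T z$.
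\end{lemma}
\begin{proof}
Let $Y$ be the set of sequences in $(2^\omega)^\omega$ whose range is $R(x)$ for some $x\geq_T z$. Then $Y$ is analytic, so it has the Baire property.

Suppose $Y$ is meager in a nonempty open set $N$. Take dense open sets $U_k$ such that $N\cap\bigcap_k U_k$ misses $Y$, and take $x\geq_T z$ such that every $U_k$ is $\Sigma^0_1(x)$. By Lemmas \ref{label} and \ref{enum}, some sequence in $N\cap\bigcap_k U_k$ has range $R(x)$. This sequence is in $Y$, a contradiction.

Hence $Y$ is comeager. Choose $w$ so that $Y$ contains a countable intersection of dense $\Sigma^0_1(w)$ sets. By Lemma \ref{enum}, every $w$-independent set is the range of a member of $Y$.
\end{proof}

\begin{theorem}\label{baire}
TD implies that every subset of $2^\omega$ has the Baire property.
\end{theorem}
\begin{proof}
Suppose $A$ does not. If every basic open set had a basic open subset in which $A$ is meager or comeager, then $A$ would differ from an open set by a meager set. So there is a basic open set with no such subset. Identifying it with $2^\omega$, we may assume that both $A$ and its complement are nonmeager in every $N_s$.

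Let $z$ be any real and take $w$ from Lemma \ref{onto}. By \DCR\ choose reals $b_n\in A\cap N_{s_n}$ such that $b_n$ lies in every dense $\Sigma^0_1(w\oplus b_0\oplus\cdots\oplus b_{n-1})$ subset of $2^\omega$.

We check that the dense set $B=\{b_n\mid n\in\omega\}$ is $w$-independent, by induction on the length of tuples. Length one is immediate. Permuting coordinates, it is enough to consider a tuple $(\vec b,b_n)$ in which $n$ is the largest index. Let $U$ be a dense $\Sigma^0_1(w)$ set of tuples of this length. For each string $s$, the set $\{\vec c\mid \exists y\in N_s\,(\vec c,y)\in U\}$ is dense and $\Sigma^0_1(w)$, so by induction it contains $\vec b$. Thus $\{y\mid(\vec b,y)\in U\}$ is a dense $\Sigma^0_1(w\oplus\vec b)$ set, and it contains $b_n$.

It follows that $R(x)=B\subseteq A$ for some $x\geq_T z$. So $\{x\mid R(x)\subseteq A\}$ is cofinal. By symmetry, so is $\{x\mid R(x)\cap A=\emptyset\}$. These sets are Turing invariant and disjoint, which contradicts TD.
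\end{proof}

\section{Pointed Trees}
We next show that TD implies sTD. We use forcing with pointed trees, which is due to Sacks \cite{Sacks}, and begin with some standard facts about the conditions.

For a perfect tree $T$ and $s\in T$, let $T_s$ be the tree of nodes of $T$ compatible with $s$. Let $T(y)$ be the path through $T$ which turns in the direction $y(n)$ at its $n$th splitting node. The map $y\mapsto T(y)$ is a homeomorphism of $2^\omega$ with $[T]$, and if $T$ is pointed then $T(y)\equiv_T T\oplus y$. A perfect subtree of a pointed tree $T$ is pointed whenever it is recursive in $T$.

\medskip\noindent\textbf{Definition:} A perfect tree $T$ is $k$-pointed if $\Phi_k^x=T$ for all $x\in[T]$. It is uniformly pointed if it is $k$-pointed for some $k$.

\begin{lemma}\label{trees}
Let $T$ be pointed.
\begin{enumerate}
\item For every real $z$ there is a pointed $S\subseteq T$ with $S\leq_T T\oplus z$, all of whose paths compute $z$.
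\item If $E$ is $\Pi^0_2(T)$ and $E\cap[T_s]$ is dense in $[T_s]$ for some $s\in T$, then there is a pointed $S\subseteq T$ with $S\leq_T T$ and $[S]\subseteq E$.
\item $T$ has a uniformly pointed subtree.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $[S]=\{T(z\oplus y)\mid y\in2^\omega\}$.

For (2), write $E=\bigcap_n U_n$ with the $U_n$ uniformly $\Sigma^0_1(T)$. Define nodes $t_u\in T$ for $u\in2^{<\omega}$ by a search recursive in $T$. Start with $t_{\langle\rangle}=s$, and let $t_{u0}$ and $t_{u1}$ be incompatible extensions of $t_u$ in $T$ whose neighborhoods are found to lie in $U_{|u|}$. Let $S$ be the set of initial segments of these nodes. Since $|t_u|\geq|u|$, we have $S\leq_T T$.

For (3), note that the $\Pi^0_2(T)$ sets $\{x\mid\Phi_k^x=T\}$ cover $[T]$. By the Baire category theorem one of them is dense in some $[T_s]$. The paths through the tree $S$ given by (2) compute $T$ uniformly, and so they compute $S$ uniformly.
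\end{proof}

For the next two lemmas, fix a countable Turing ideal $\mathcal I$ and let $\PP$ be the set of pointed trees in $\mathcal I$. A set $D\subseteq\PP$ is dense if every tree in $\PP$ has a subtree in $D$. A real $x$ meets $D$ if $x\in[T]$ for some $T\in D$, and $x$ is $\mathcal D$-generic if it meets every member of the family $\mathcal D$. If $\mathcal D$ is a countable family of dense sets, then every $T\in\PP$ has a $\mathcal D$-generic path. To find one, take a descending sequence of subtrees of $T$ passing through each member of $\mathcal D$, and use compactness.

We show that genericity is preserved by Turing equivalence. We force two reductions to be inverse to each other, pass to the image tree, and pull dense sets back from it. Anderson \cite[Lemma 2.2]{Anderson} uses the same device to transfer Cohen genericity to a perfect tree. What matters here is that the image tree is again a condition.

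\begin{lemma}\label{saturate}
For every countable family $\mathcal D$ of dense subsets of $\PP$ there is a countable family $\mathcal D'$ of dense subsets of $\PP$ such that if $x$ is $\mathcal D'$-generic, then every $y\equiv_T x$ is $\mathcal D$-generic.
\end{lemma}
\begin{proof}
For indices $i$ and $j$, let $E_{i,j}$ be the $\Pi^0_2$ set of reals $x$ such that $y=\Phi_i^x$ is total and $\Phi_j^y=x$.

\begin{claim}
If $S\in\PP$ and $[S]\subseteq E_{i,j}$, then $\Phi_i$ maps $[S]$ onto the set of paths through a tree $\Phi_i(S)\in\PP$. These paths lie in $E_{j,i}$.
\end{claim}
\begin{proof}
The map $\Phi_i$ is continuous and injective on the compact set $[S]$, so its image is the set of paths through a perfect tree $S^*$. Given $n$, compactness lets us find, recursively in $S$, a level of $S$ on which every node makes $\Phi_i$ converge at all inputs below $n$. The resulting strings are exactly the nodes of $S^*$ of length $n$. Hence $S^*\leq_T S$, and $S^*\in\mathcal I$. A path through $S^*$ computes a path through $S$ by $\Phi_j$, so it computes $S$ and then $S^*$. Thus $S^*$ is pointed. The last assertion is immediate.
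\end{proof}

For $D\in\mathcal D$, let
$$D_{i,j}=\{S\in\PP\mid [S]\cap E_{i,j}=\emptyset,\ \text{or }[S]\subseteq E_{i,j}\text{ and }\Phi_i(S)\in D\}.$$
To see that $D_{i,j}$ is dense, let $T\in\PP$. If some $[T_s]$ misses $E_{i,j}$, then $T_s\in D_{i,j}$. Otherwise Lemma \ref{trees}(2) gives a subtree $S\in\PP$ of $T$ with $[S]\subseteq E_{i,j}$. Choose a subtree $S'\in D$ of $\Phi_i(S)$. By the claim with $i$ and $j$ exchanged, $\Phi_j(S')$ is in $\PP$. It is a subtree of $S$ whose image under $\Phi_i$ is $S'$, so it belongs to $D_{i,j}$.

Let $\mathcal D'$ consist of all the sets $D_{i,j}$. Suppose $x$ is $\mathcal D'$-generic and $y\equiv_T x$, with $y=\Phi_i^x$ and $x=\Phi_j^y$. Given $D\in\mathcal D$, take $S\in D_{i,j}$ with $x\in[S]$. Since $x\in E_{i,j}$, the second alternative holds for $S$. So $y$ is a path through $\Phi_i(S)\in D$.
\end{proof}

We also need Theorem \ref{baire} in terms of this forcing.

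\begin{lemma}\label{decide}
Assume TD and let $X\subseteq 2^\omega$. There is a countable family $\mathcal D$ of dense subsets of $\PP$ such that either
\begin{enumerate}
\item no $\mathcal D$-generic real is in $X$, or
\item for some $T\in\PP$, every $\mathcal D$-generic path through $T$ is in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $T,T'\in\PP$, the trees $S\in\PP$ for which $[S]$ is contained in or disjoint from $[T]\cap[T']$ form a dense set, because $[T]\cap[T']$ is closed. Let $\mathcal D_0$ be the family of these dense sets, and let $G$ be the set of $\mathcal D_0$-generic reals. The sets $[T]\cap G$ for $T\in\PP$ form a base of nonempty clopen sets for a topology on $G$. This topology refines the usual one. It has no isolated points, since each $T\in\PP$ has two subtrees in $\PP$ with no common path.

The map $x\mapsto\{T\in\PP\mid x\in[T]\}$ embeds $G$ in the Cantor space $2^\PP$, and the closure of the image is perfect. So $G$ is homeomorphic to a dense subspace of $2^\omega$. The trace of a meager set on a dense subspace is meager in that subspace. By Theorem \ref{baire}, then, $X\cap G$ has the Baire property in $G$. Hence either $X\cap G$ is meager in $G$, or $([T]\cap G)\setminus X$ is meager in $G$ for some $T\in\PP$.

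In either case, cover the meager set by closed nowhere dense subsets $F_n$ of $G$. Each set $D_n=\{S\in\PP\mid[S]\cap F_n=\emptyset\}$ is dense. Indeed, given $S\in\PP$, take $x\in([S]\cap G)\setminus F_n$ and $S'\in D_n$ with $x\in[S']$. Since $x\in G$, some tree in $\PP$ is a subtree of both $S$ and $S'$. We let $\mathcal D=\mathcal D_0\cup\{D_n\mid n\in\omega\}$. Every $\mathcal D$-generic real lies in $G$ and outside the meager set, as required.
\end{proof}

It remains to choose the ideal.

\begin{theorem}\label{std}
TD implies sTD.
\end{theorem}
\begin{proof}
Let $X$ be cofinal. Its closure under $\equiv_T$ is invariant and cofinal, so by TD it contains the cone above some real $z_0$. For each pointed tree $T$, let
$$Z_T=\{x\mid \text{every path through $T$ that is Turing equivalent to $x$ lies in $X$}\}.$$
This set is Turing invariant. Say that $z$ decides $T$ if the cone above $z$ is contained in $Z_T$ or disjoint from $Z_T$. By TD each $T$ is decided by some real, and taking a join we can decide countably many trees at once. By \DCR\ there are reals $z_0\leq_T z_1\leq_T\cdots$ such that $z_{n+1}$ decides every pointed tree recursive in $z_n$. Let $\mathcal I$ be the ideal which they generate, and let $\PP$ be the set of pointed trees in $\mathcal I$.

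Take $\mathcal D$ from Lemma \ref{decide} and then $\mathcal D'$ from Lemma \ref{saturate}. For each $n$, the trees in $\PP$ all of whose paths compute $z_n$ form a dense set, by Lemma \ref{trees}(1). So there is a $\mathcal D'$-generic real $x$ which computes every $z_n$. Every real Turing equivalent to $x$ is $\mathcal D$-generic.

Since $x\geq_T z_0$, one of these reals is in $X$. This rules out the first case of Lemma \ref{decide}. Let $T\in\PP$ be as in the second case. Then $x\in Z_T$. Some $z_n$ decides $T$, and $x$ lies in the cone above $z_n$, so this cone is contained in $Z_T$. In particular, every path through $T$ which computes $z_n$ is in $X$. By Lemma \ref{trees}(1), $T$ has a pointed subtree $S$ with $[S]\subseteq X$.
\end{proof}

\section{Arbitrary Games}
We now pass from sTD to AD. It is well known that it suffices to consider games in which players I and II alternately choose bits. Fix a payoff set $A\subseteq2^\omega$, so that I wins a play if it lies in $A$ and II wins otherwise. By Lemma \ref{trees}(3), we may always take the trees provided by sTD to be uniformly pointed.

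The argument runs as follows. We show that if one player has no winning strategy, then the other can be sure of winning at least one of infinitely many simultaneous copies of the game. (Simultaneous play of this kind was studied by Blass \cite{Blass}.) If the game is undetermined, both players can do this. We then set many copies of their two procedures against each other, in the way that Marks \cite{Marks} combines strategies in his work on Borel colorings and disjoint complete sections. This lets us destroy the $n$-pointed trees, for one $n$ at a time, while keeping a cofinal set.

In the simultaneous game we allow a player to pass, which we denote by $\pass$. For a finite or infinite sequence $u$ from $\{0,1,\pass\}$, let $\overline u$ be the result of deleting the passes. It is I's turn after a finite sequence $u$ if $\overline u$ has even length, and II's turn otherwise. Thus a player who passes keeps the turn.

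\medskip\noindent\textbf{Definition:} A run is a sequence $u\in\{0,1,\pass\}^\omega$. If $\overline u$ is infinite, the winner of $u$ is the winner of the play $\overline u$. If $\overline u$ is finite, the player who passes forever loses and the other wins. An array is a sequence $a=\langle a_e\mid e\in\omega\rangle$ of runs.

\medskip
We code arrays by reals so that a computation with oracle $z\oplus a$ can consult, in its first $t$ steps, only entries $a_d(t')$ with $t'<t$.

\medskip\noindent\textbf{Definition:} Player $Q$ follows the real $z$ in the array $a$ if, whenever it is $Q$'s turn after $a_e\res t$,
$$a_e(t)=\begin{cases}\Phi_e^{z\oplus a}\big(\overline{a_e\res t}\big)&\text{if this computation halts within $t$ steps,}\\ \pass&\text{otherwise.}\end{cases}$$

\medskip
By our convention, this rule determines $a_e(t)$ from $z$, $e$ and $\langle a_d\res t\mid d\in\omega\rangle$.

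\begin{lemma}\label{weak}
Assume sTD. Let $P$ be a player with no winning strategy, and let $Q$ be the other player. Then there is a real $z$ such that $Q$ wins at least one run of every array in which $Q$ follows $z$.
\end{lemma}
\begin{proof}
Suppose not. Then
$$X=\{z\oplus a\mid Q\text{ follows $z$ in $a$, and $P$ wins every run of $a$}\}$$
is cofinal. Let $T$ be uniformly pointed with $[T]\subseteq X$. We will use $T$ to define a winning strategy for $P$.

For $v\in\{0,1,\pass\}^\omega$, let $h(v)=T(y)$, where $y$ codes $v$ using two bits for each symbol. Since $T$ is uniformly pointed, $h(v)$ computes $v$ uniformly. So there is an index $e$ such that for all $v$ and all $s\in 2^{<\omega}$,
$$\Phi_e^{h(v)}(s)=\overline v\big(\lfloor|s|/2\rfloor\big)\quad\text{whenever the right side is defined.}$$
Write $h(v)=z\oplus a$ and let $p(v)=\overline{a_e}$. We have three facts about any position $s\subseteq p(v)$.
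\begin{enumerate}
\item If it is $P$'s turn at $s$, then $p(v)$ properly extends $s$. This is because $P$ wins $a_e$.
\item If it is $Q$'s turn at $s$ and $\overline v(\lfloor|s|/2\rfloor)=b$, then $sb\subseteq p(v)$. This is because $Q$ follows $z$ in $a$, and so passes at $s$ until $\Phi_e^{h(v)}(s)$ halts and then plays $b$.
\item There is an $m$ such that $s\subseteq p(v')$ for all $v'$ extending $v\res m$. This is because $h$ is continuous.
\end{enumerate}

During the game, $P$ keeps a finite sequence $w$ from $\{0,1,\pass\}$, initially empty. He ensures at each position $s$ that $\overline w$ lists the moves of $Q$ in $s$, and that $s\subseteq p(v)$ for all $v\supseteq w$. If it is $Q$'s turn at $s$, then $Q$ has made $\lfloor|s|/2\rfloor$ moves. When $Q$ plays $b$, player $P$ replaces $w$ by $wb$, and the conditions are preserved by (2). If it is $P$'s turn at $s$, he considers $v=w\pass^\omega$. By (1) there is a bit $b$ with $sb\subseteq p(v)$. By (3) there is a least $m$ such that $sb\subseteq p(v')$ for all $v'\supseteq w\pass^m$. He plays $b$ and replaces $w$ by $w\pass^m$.

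The sequences $w$ have an infinite union $v$, and the resulting play is $p(v)$. Since $h(v)\in X$, this play is won by $P$. So $P$ has a winning strategy, a contradiction.
\end{proof}

Suppose now that sTD holds and neither player has a winning strategy. Fix reals $z_{\mathrm I}$ and $z_{\mathrm{II}}$ given by Lemma \ref{weak} for $Q=\mathrm I$ and $Q=\mathrm{II}$. By a packing we mean a set of injective functions $f:\omega\to2^\omega$ whose ranges are pairwise disjoint.

\begin{lemma}\label{split}
For any packings $F_{\mathrm I}$ and $F_{\mathrm{II}}$ there is a set of reals $Y(F_{\mathrm I},F_{\mathrm{II}})$ which meets the range of each member of $F_{\mathrm I}$, and whose complement meets the range of each member of $F_{\mathrm{II}}$. It is defined uniformly from the packings and $A,z_{\mathrm I},z_{\mathrm{II}}$.
\end{lemma}
\begin{proof}
We assign a run $u_x$ to every real $x$, defining $u_x(t)$ for all $x$ at once by recursion on $t$. Suppose it is $Q$'s turn after $u_x\res t$. If $x$ is not in the range of any member of $F_Q$, let $u_x(t)=\pass$. Otherwise $x=f(e)$ for a unique $f\in F_Q$ and a unique $e$. Let $u_x(t)$ be the value which the rule for following $z_Q$ prescribes, for run $e$ at time $t$, in the array $\langle u_{f(d)}\mid d\in\omega\rangle$. This uses only the sequences $u_{f(d)}\res t$, which are already defined.

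For each $f\in F_Q$, player $Q$ follows $z_Q$ in $\langle u_{f(d)}\mid d\in\omega\rangle$, and hence wins one of these runs. So we may take $Y(F_{\mathrm I},F_{\mathrm{II}})=\{x\mid \text{I wins }u_x\}$.
\end{proof}

We will apply this lemma infinitely often, thinning out continuum many trees after each application. We cannot choose one subtree of each. Instead we use the fact that distinct $k$-pointed trees have no common path, which lets us keep all suitable subtrees with the least possible index $k$.

\begin{theorem}\label{ad}
sTD implies AD.
\end{theorem}
\begin{proof}
Suppose the game with payoff $A$ is undetermined, and keep the notation above. Call a set $\mathcal T$ of pointed trees disjoint if no two of its members have a common path. For such a set, let $F(\mathcal T)$ consist of the functions
$$f_{T,y}(e)=T(0^e1y)\qquad(T\in\mathcal T,\ y\in2^\omega).$$
This is a packing, and every value of $f_{T,y}$ computes $y$. The set $\mathcal P_n$ of all $n$-pointed trees is disjoint.

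We define disjoint sets $\mathcal T_n$ and sets of reals $Y_n$ by recursion. For each real $z$, let $T^z$ be the pointed tree with $[T^z]=\{z\oplus y\mid y\in2^\omega\}$. Let $\mathcal T_0=\{T^z\mid z\in2^\omega\}$. Given $\mathcal T_n$, let
$$Y_n=Y\big(F(\mathcal T_n),F(\mathcal P_n)\big).$$
By Lemma \ref{split}:
\begin{enumerate}
\item for every $T\in\mathcal T_n$, the set $Y_n\cap[T]$ is cofinal;
\item no $n$-pointed tree has all of its paths in $Y_n$.
\end{enumerate}
For $T\in\mathcal T_n$, let $k_n(T)$ be the least $k$ such that some $k$-pointed tree $S$ has $[S]\subseteq Y_n\cap[T]$. This exists by (1) and sTD. Let
$$\mathcal T_{n+1}=\{S\mid \text{for some }T\in\mathcal T_n,\ S\text{ is $k_n(T)$-pointed and }[S]\subseteq Y_n\cap[T]\}.$$
Distinct trees arising from the same $T$ have no common path because they are pointed with the same index. Trees arising from different members of $\mathcal T_n$ have no common path because $\mathcal T_n$ is disjoint. So $\mathcal T_{n+1}$ is disjoint, and the recursion continues. It involves no choices.

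Let $X=\bigcap_nY_n$, and let $z$ be any real. Every $T\in\mathcal T_n$ has a subtree in $\mathcal T_{n+1}$. By \DCR\ there are trees $T^z=S_0\supseteq S_1\supseteq\cdots$ with $S_n\in\mathcal T_n$, and by compactness they have a common path $x$. Then $x\geq_T z$, and $x\in[S_{n+1}]\subseteq Y_n$ for every $n$. Hence $X$ is cofinal. By sTD there is an $n$ and an $n$-pointed tree $S$ with $[S]\subseteq X\subseteq Y_n$. This contradicts (2).
\end{proof}

We can now close the circle of implications.

\begin{theorem}\label{main}
Over ZF + \DCR, the statements TD, sTD and AD are equivalent.
\end{theorem}
\begin{proof}
AD implies TD by Martin \cite{Martin}. TD implies sTD by Theorem \ref{std}, and sTD implies AD by Theorem \ref{ad}.
\end{proof}

In particular, under \DCR\ every consequence of AD follows from TD, including Lebesgue measurability, the perfect set property and Wadge's lemma. The theorem also bears on Martin's conjecture. A function $f:2^\omega\to2^\omega$ is uniformly Turing invariant if there is a map $u:\omega^2\to\omega^2$ such that whenever $x\equiv_T y$ via the indices $(i,j)$, we have $f(x)\equiv_T f(y)$ via $u(i,j)$. Part I of the uniform Martin conjecture states that every such $f$ has constant degree on a cone or satisfies $f(x)\geq_T x$ on a cone. Bard \cite{Bard} showed that over ZF + DC this statement is equivalent to TD. Together with Theorem \ref{main}, this gives the following.

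\begin{corr}
Over ZF + DC, part I of the uniform Martin conjecture is equivalent to AD.
\end{corr}

Beyond countable choice, which follows from TD \cite{PY}, we used \DCR\ once in each of Theorems \ref{baire}, \ref{std} and \ref{ad}. We do not know whether TD implies AD in ZF alone.

\begin{thebibliography}{99}
\bibitem{Anderson} B. A. Anderson, Reals $n$-generic relative to some perfect tree, \emph{J. Symbolic Logic} 73 (2008), 401--411.
\bibitem{Bard} V. Bard, Uniform Martin's conjecture, locally, \emph{Proc. Amer. Math. Soc.} 148 (2020); arXiv:1907.10766.
\bibitem{Blass} A. Blass, Degrees of indeterminacy of games, \emph{Fund. Math.} 77 (1972), 151--166.
\bibitem{CK} R. Chen and A. S. Kechris, Structurable equivalence relations, \emph{Fund. Math.} 242 (2018); arXiv:1606.01995.
\bibitem{Cody} S. Cody, Note on $\mathsf{TD}+\mathsf{DC}_{\mathbb R}$ implying $\mathsf{AD}^{L(\mathbb R)}$, \emph{J. Symbolic Logic} 89 (2024); arXiv:2110.01135.
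\bibitem{HHS} C. Hamel, H. Horowitz and S. Shelah, Turing invariant sets and the perfect set property, \emph{Math. Logic Quart.} 66 (2020); arXiv:1912.12558.
\bibitem{Harrington} L. Harrington, Analytic determinacy and $0^\#$, \emph{J. Symbolic Logic} 43 (1978), 685--693.
\bibitem{Marks} A. S. Marks, A determinacy approach to Borel combinatorics, \emph{J. Amer. Math. Soc.} 29 (2016), 579--600.
\bibitem{Martin} D. A. Martin, The axiom of determinateness and reduction principles in the analytical hierarchy, \emph{Bull. Amer. Math. Soc.} 74 (1968), 687--689.
\bibitem{Martin70} D. A. Martin, Measurable cardinals and analytic games, \emph{Fund. Math.} 66 (1970), 287--291.
\bibitem{PWY} Y. Peng, L. Wu and L. Yu, Some consequences of TD and sTD, \emph{J. Symbolic Logic} 88 (2023); arXiv:2107.10470.
\bibitem{PY} Y. Peng and L. Yu, TD implies $\mathrm{CC}_{\mathbb R}$, \emph{Adv. Math.} 384 (2021); arXiv:2012.10003.
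\bibitem{Sacks} G. E. Sacks, Forcing with perfect closed sets, in \emph{Axiomatic Set Theory}, Proc. Sympos. Pure Math. XIII, Part I, Amer. Math. Soc., 1971, 331--355.
\bibitem{Sami} R. L. Sami, Turing determinacy and the continuum hypothesis, \emph{Arch. Math. Logic} 28 (1989), 149--154.
\bibitem{Woodin} W. H. Woodin, Turing determinacy and Suslin sets, \emph{New Zealand J. Math.} 52 (2021), 845--863.
\end{thebibliography}
\end{document}
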